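# There is no Jakobson–Rees theorem for the exponential family

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no exponential map has an invariant probability measure equivalent to Lebesgue measure, with no assumption on the singular orbit. We also prove that the Collet–Eckmann parameters of the exponential family have Lebesgue measure zero. Both statements are the opposite of what holds for rational maps. In contrast, we construct a transcendental entire function that does have an invariant probability measure equivalent to Lebesgue measure.

## 1. Introduction

Let $g_\kappa(z)=e^z+\kappa$. A translation conjugates $g_\kappa$ to $\lambda e^z$, where $\lambda=e^\kappa$. Its only singular value is $\kappa$. Put
$$u_n=g_\kappa^n(\kappa),\qquad D_n=(g_\kappa^n)'(\kappa)=e^{u_0+\dots+u_{n-1}},\qquad S_n=\sum_{j=0}^n|D_j|,\qquad S_{-1}=0 .$$
Let $J$ be the Julia set and $P=\overline{\{u_n\}}\subset\mathbb C$ the postsingular set. The parameter $\kappa$ is *hyperbolic* if $g_\kappa$ has an attracting cycle. It is *Collet–Eckmann* if $\liminf\frac1n\log|D_n|>0$. An *acip* is an invariant probability measure that is absolutely continuous with respect to area.

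In the real quadratic family, and among rational maps, a set of parameters of positive measure is Collet–Eckmann and has an acip (Jakobson [J], Benedicks–Carleson [BC], Rees [R1], Aspenberg [A]). For entire functions the following was known.

**Invariant measures.** Dobbs [D1] constructs, under a recurrence hypothesis, a σ-finite invariant measure equivalent to area. For maps with a pole he gives a necessary condition for it to be finite. For exponential maps, acips had been excluded in two cases:

- when the singular orbit escapes rapidly (Lyubich [Ly], Rees [R2], Hemke [H]);
- when it is bounded and $J=\mathbb C$ (Dobbs–Skorulski [DS], Kotus–Świątek [KS]).

Dobbs conjectured that no exponential map has an acip [D2, Conjecture 2]. The existence of acips for transcendental entire maps is described as an open question in [DS]. I know of no earlier example equivalent to area.

**Parameter space.** Hubbard suggested that hyperbolic parameters have full measure (see [D2]). The map $e^z$ is a density point of hyperbolic maps (Wang–Zhang [WZ]), and so is every Misiurewicz map [D2]. Badeńska [Ba] proved that Misiurewicz parameters have measure zero. Aspenberg and Cui [AC] extended this to all non-recurrent parameters, meaning those with $\kappa\in J$ and $\kappa\notin\omega(\kappa)$. These results leave open an analogue of the Jakobson–Rees theorem, whose parameters are typically recurrent.

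We prove three theorems.

**Theorem A.** *Let $\kappa\in\mathbb C$ be arbitrary and let $\mu$ be an acip of $g_\kappa$. Then $g_\kappa$ is injective on a set of full $\mu$-measure, and $\mu$ is carried by the union of $P$ and the periodic Siegel discs. In particular, no exponential map has a finite invariant measure equivalent to area.*

So for exponential maps the measure of [D1] is always infinite. There is no acip at all if $P$ has zero area and there is no Siegel disc. There is also none if $g_\kappa$ is conservative, since the set where the density is positive would then be $2\pi i$-periodic up to a null set.

**Theorem B.** *The set of Collet–Eckmann parameters has Lebesgue measure zero.*

No condition on recurrence is imposed. Non-recurrent parameters are Collet–Eckmann (see [AC, §2]), so Theorem B contains the measure-zero theorems of [Ba] and [AC].

**Theorem C.** *There is a postsingularly finite transcendental entire function, with Julia set $\mathbb C$, that has an invariant probability measure equivalent to area.*

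**What is not proved.** Dobbs's conjecture needs an exception, because a cycle of Siegel discs carries acips. The only other case that Theorem A leaves open is an invariant subset of $P\cap J$ of positive area on which the map is injective. Whether such sets exist is a question of Lim [Li, Question J], also posed there for rational maps. We do not settle it, and we do not prove Hubbard's conjecture.

**Conventions.** $B(a,s)$ is a disc and $|E|$ is the area of a set $E$. The positive constants $c,C$ may change from line to line. We use Koebe's theorems and these standard facts about $g_\kappa$ [E, EL].

- Escaping points and repelling periodic points are dense in $J$.
- Every Fatou component eventually maps to an attracting basin, a parabolic basin or a Siegel disc.
- An attracting cycle attracts $\kappa$. Hence hyperbolic parameters are not Collet–Eckmann.
- Indifferent cycles are not persistent in $\kappa$. Hence the parameters having one form a null set.

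We also use an elementary fact.

**(E)** If $h$ is holomorphic and $|h'/A-1|\le\frac12$ on $B(a,s)$, then $h$ is injective there and its image contains $B(h(a),|A|s/2)$. In particular, for $s\le\frac14$, $g_\kappa$ maps a subdomain of $B(z,s)$ conformally onto $B(g_\kappa(z),se^{\operatorname{Re}z}/2)$.

## 2. Two lemmas

The first lemma is standard. For part (b) compare [WZ, D2].

**Lemma 1.** *Let $g=g_\kappa$.*

*(a) If $|z-\kappa|S_{n-1}\le\frac1{10}$, then for $0\le j\le n$,*
$$|(g^j)'(z)/D_j-1|\le\tfrac14,\qquad |g^j(z)-u_j|\le\tfrac54|z-\kappa||D_j| .$$

*(b) If $\operatorname{Re}u_n\le-\log S_n-4$ for some $n$, then $\kappa$ is hyperbolic.*

*Proof.* (a) Use induction on $j$, for all such $z$ at once. We have $(g^j)'(z)/D_j=\exp\sum_{i<j}(g^i(z)-u_i)$, and the sum has modulus at most $\frac18$. This gives the first inequality. Integration gives the second.

(b) Let $s=1/(10S_n)$. On $B(\kappa,s)$, part (a) gives $|g^{n+1}(z)-\kappa|\le e^{\operatorname{Re}u_n+1/8}<s/2$. So $g^{n+1}$ has an attracting fixed point. ∎

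The second lemma says that orbits travel far to the right with surprisingly large probability. It adapts an argument from [Mc, DS], and it lets the parameter depend on the initial point.

Given $0<\delta_0\le1$ and $L>0$, call a disc *admissible* if it is $B(a,\delta_0)$ with $|\operatorname{Re}a|\le L$, or $B(a,8)$ with $\operatorname{Re}a\ge0$.

**Lemma 2.** *Suppose $J(g_{\kappa_0})=\mathbb C$ and fix $\delta_0,L$. There are $\varepsilon>0$ and $T_0$ with the following property. Let $B$ be admissible, let $k:B\to B(\kappa_0,\varepsilon)$ be holomorphic, and put*
$$\varphi_0(\zeta)=\zeta,\qquad \varphi_{j+1}=e^{\varphi_j}+k .$$
*For every $T\ge T_0$ there are $m\le\log T$ and an open set $E\subset B$ with $|E|\ge1/\log T$ such that, for each $\zeta\in E$:*

- *$\operatorname{Re}\varphi_m(\zeta)>T$;*
- *$\varphi_m$ maps a neighbourhood of $\zeta$ in $B$ conformally onto $B(\varphi_m(\zeta),1)$.*

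*Proof.* We take $\varepsilon\le1$ and fix $X_0$ large in terms of $|\kappa_0|$. A *$(j,X)$-piece* is a subdomain of $B$ that $\varphi_j$ maps conformally onto a disc $B(a,8)$ with $\operatorname{Re}a\ge X$. If $\psi$ is the inverse map, the *weight* of the piece is $|\psi'(a)|^2$.

*A first piece.* We claim that for small $\varepsilon$ there is a $(j,X_0)$-piece with $j\le j_0$ and weight at least $c_0>0$, where $j_0,c_0$ do not depend on $B$ or $k$.

If $B=B(a,8)$ with $\operatorname{Re}a\ge X_0$, take $B$ itself. Otherwise translate $B$ by a multiple of $2\pi i$, which does not affect $\varphi_j$ for $j\ge1$. We may then assume that $B$ contains one of finitely many fixed discs.

In each fixed disc choose an escaping point $\zeta$ of $g=g_{\kappa_0}$. Then $\operatorname{Re}g^j(\zeta)\to+\infty$. By repeated use of (E), for some $j\ge1$ there is an inverse branch $\psi$ of $g^j$ mapping a disc $B(a,20)$, with $\operatorname{Re}a\ge X_0$, into the fixed disc. As $\varepsilon\to0$, $\varphi_j\circ\psi$ tends to the identity uniformly on $B(a,20)$ and uniformly in $k$. The claim follows from Cauchy's estimate and (E).

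*The inductive step.* Consider a $(j,X)$-piece with $X\ge X_0$ and inverse map $\psi$ on $B(a,8)$. Choose $b$ with $\operatorname{Re}b=\operatorname{Re}a$, $\operatorname{Im}b\in2\pi\mathbb Z$ and $|b-a|\le\pi$. Then $e^b$ is real and at least $e^X$. Let
$$h(w)=\varphi_{j+1}(\psi(w))=e^w+k(\psi(w)).$$
On $B(b,\frac14)$ Cauchy's estimate gives $|(k\circ\psi)'|\le1$, so $|h'/e^b-1|\le\frac12$. By (E), $h$ is injective there and covers $B(h(b),e^b/8)$.

This disc contains at least $ce^{2b}$ disjoint discs of radius $8$, whose centres have real part at least $e^X/2$. They give disjoint $(j+1,e^X/2)$-pieces inside the original piece. By Koebe's theorem each has weight at least $c|\psi'(a)|^2e^{-2b}$. So their total weight is at least $c_1$ times the original weight, with $c_1>0$ absolute.

*Conclusion.* Put $X_{i+1}=e^{X_i}/2$, and let $i$ be least with $X_i>T+1$. Then $i=o(\log\log T)$. We obtain disjoint $(m,X_i)$-pieces with $m\le j_0+i$ and total weight at least $c_0c_1^i$. Let $E$ be the union of the corresponding sets $\psi(B(a,1))$. Each has area at least $\pi|\psi'(a)|^2$. Hence $|E|\ge c_0c_1^i\ge1/\log T$ for large $T$. ∎

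## 3. Proof of Theorem A

Write $g=g_\kappa$. By Poincaré recurrence, the part of $\mu$ on the Fatou set is carried by the periodic Siegel discs, and $g$ is injective on their union. The Fatou and Julia sets are completely invariant. So we may assume that $\mu(J)=1$. Let $\rho$ be the density of $\mu$.

As in Ledrappier [Le], we use the natural extension. This is the space of backward orbits $\omega=(z_0,z_{-1},\dots)$, with the invertible map $\hat g\omega=(g(z_0),z_0,\dots)$. It carries an invariant probability $\hat\mu$ under which each coordinate has law $\mu$.

Let $G_n$ be the germ of $g^{-n}$ sending $z_0$ to $z_{-n}$. Define the Borel function
$$\operatorname{rad}(\omega)=\sup\{s\ge0:\text{ every }G_n\text{ extends holomorphically to }B(z_0,s)\}.$$
Then $\operatorname{dist}(z_0,P)\le\operatorname{rad}(\omega)\le|z_0-\kappa|$. On $B(z_0,\operatorname{rad}\omega)$ each $G_n$ is univalent, and it omits $\kappa$ because $G_n=g\circ G_{n+1}$. Koebe's one-quarter theorem, applied at $\hat g^m\omega$, therefore gives
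$$\operatorname{rad}(\hat g^m\omega)\le4|z_0-\kappa|\,|(g^m)'(z_0)|.\tag{1}$$

We show that $\operatorname{rad}=0$ almost everywhere, which gives $\mu(P)=1$. We then deduce injectivity.

For a disc $D=B(a,s)$, let $Z_D$ be the set of $\omega$ with $z_0\in D$ for which every $G_n$ extends to $2D=B(a,2s)$.

**Lemma 3.** *There is an absolute constant $C$ such that, for every Borel set $E\subset D$,*
$$C^{-1}\hat\mu(Z_D)\frac{|E|}{|D|}\le\hat\mu(Z_D\cap\{z_0\in E\})\le C\hat\mu(Z_D)\frac{|E|}{|D|}.$$

*Proof.* We may assume that $D$ contains a point $y\in J$. Let $\mathcal G_n$ be the set of inverse branches of $g^n$ on $2D$. Their images are disjoint, and
$$\hat\mu(Z_D\cap\{z_0\in E\})=\lim_n\sum_{G\in\mathcal G_n}\mu(G(E)).\tag{2}$$

We claim that the sets $G(D)$, $G\in\mathcal G_n$, that meet a given compact set have diameters tending uniformly to $0$. Since $g$ is injective on $G(2D)$, that set contains no disc of radius greater than $\pi$. By Koebe's theorem, the branches in question form a locally bounded family on $2D$.

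If the claim failed, branches of orders $n_i\to\infty$ would converge to a univalent map $G$. Then $G(y)\in J$, and for large $i$ the maps $g^{n_i}$ would send a fixed neighbourhood of $G(y)$ into $2D$. This contradicts Cauchy's estimate at a repelling periodic point in that neighbourhood.

Let $\rho_G$ be the mean of $\rho$ on $G(D)$. Then
$$\sum_{G\in\mathcal G_n}\int_{G(D)}|\rho-\rho_G|\longrightarrow0 .$$
Indeed, the claim gives this for continuous functions of compact support, and the left side is a seminorm bounded by $2\|\rho\|_1$. Consequently
$$\sum_G\mu(G(E))=\sum_G\mu(G(D))\frac{|G(E)|}{|G(D)|}+o(1).$$
Koebe's distortion theorem and (2) finish the proof. ∎

**Proposition 4.** *$\operatorname{rad}=0$ almost everywhere.*

*Proof.* We estimate $\alpha(R)=\hat\mu\{\operatorname{rad}\ge R\}$ from both sides.

*Upper bound.* Let $R$ be large, let $p=\lfloor\sqrt R\rfloor$, and put
$$I=\{x\in\mathbb R:\ R^{-1}\le e^x|D_j|\le100R\ \text{ for some }0\le j\le p\}.$$
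Whatever the numbers $D_j$ are, $I$ has length at most $C\sqrt R\log R$. Cover the plane by discs $D$ of radius $R/4$ with bounded overlap. If $\operatorname{rad}\omega\ge R$ and $z_0\in D$, then $\omega\in Z_D$. So Lemma 3 gives
$$\hat\mu\{\operatorname{rad}\ge R,\ \operatorname{Re}z_0\in I\}\le CR^{-1/2}\log R .\tag{3}$$

Now suppose that $\operatorname{rad}\omega\ge R$ and $x=\operatorname{Re}z_0\notin I$. Let $k$ be the least $j\le p$ with $e^x|D_j|>100R$, and let $k=p+1$ if there is none. Then $e^x|D_j|<1/R$ for $j<k$, so $e^xS_{k-1}\le\frac1{20}$. Thus Lemma 1(a) applies on $B(\kappa,2e^x)$ up to time $k$.

Since $|g(z_0)-\kappa|=e^x$, inequality (1) applied to $\hat g\omega$ gives
$$\operatorname{rad}(\hat g^{j+1}\omega)\le5e^x|D_j|<R\qquad(0\le j<k).$$
By (E), $\operatorname{rad}(\hat g\omega)\ge e^x/8$. If $k\le p$, then (E) applied to $g^k$ on $B(g(z_0),e^x/8)$ gives
$$\operatorname{rad}(\hat g^{k+1}\omega)\ge e^x|D_k|/16>2R .$$

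So the first return of $\omega$ to $Y=\{\operatorname{rad}\ge R\}$ either takes more than $p$ steps or lands in $\{\operatorname{rad}\ge2R\}$. By Kac's lemma the first event has measure at most $1/p$. The first return map preserves $\hat\mu|_Y$, so the second event has measure $\alpha(2R)$. Together with (3),
$$\alpha(R)\le\alpha(2R)+CR^{-1/2}\log R .$$
Since $\operatorname{rad}$ is finite, $\alpha(2^iR)\to0$. Summing over $i$ gives
$$\alpha(R)\le CR^{-1/2}\log R .\tag{4}$$

*Lower bound.* Suppose $\hat\mu\{\operatorname{rad}>0\}>0$. Then $\hat\mu(Z_D)>0$ for some disc $D$ of radius at most $1$. By Lemma 3, $\mu$ dominates a positive multiple of area on $D$. Hence $D\subset J$, and so $J=\mathbb C$.

Apply Lemma 2 with $B=D$ and the constant parameter $\kappa$, obtaining $m$ and $E$. If $\omega\in Z_D$ and $z_0\in E$, then $\operatorname{rad}(\hat g^m\omega)\ge1$. By (E), $\operatorname{rad}(\hat g^{m+1}\omega)\ge e^T/8$. Lemma 3 and invariance give
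$$\alpha(e^T/8)\ge c/\log T$$
for all large $T$. This contradicts (4). ∎

**Proposition 5.** *$g$ is injective on a set of full $\mu$-measure.*

*Proof.* We count obstructed inverse branches, as Briend and Duval [BD] do for the measure of maximal entropy. Define, $\mu$-almost everywhere,
$$q_n(z)=\frac{\rho(z)}{\rho(g^nz)\,|(g^n)'(z)|^2}=\prod_{j<n}q_1(g^jz).$$
Invariance says that $\sum_{g(z)=w}q_1(z)=1$ for $\mu$-almost every $w$. So $q_1\le1$, and it suffices to prove that $q_1=1$ $\mu$-almost everywhere.

Suppose not. Apply Birkhoff's theorem to $\hat g^{-1}$ and $1-q_1$, and use $\log q_1\le-(1-q_1)$. We obtain $\theta<1$, an integer $N$, and a set $Y$ with $\hat\mu(Y)=\beta>0$, such that
$$q_n(z_{-n})\le\theta^n\qquad(\omega\in Y,\ n>N).$$
Increase $N$ so that $\sum_{n>N}\theta^n<\beta$. Up to a null set, $\mathbb C\setminus\{u_0,\dots,u_N\}$ is a disjoint union of discs. One of them, $U$, satisfies
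$$\hat\mu(Y\cap\{z_0\in U\})\ge\beta\mu(U)>0 .$$

By Proposition 4, for almost every $\omega$ with $z_0\in U$ there is a largest $n$ for which $G_n$ extends to $U$. Then $\kappa\in G_n(U)$, since otherwise a branch of $\log(G_n-\kappa)$ would extend $G_{n+1}$. Hence $u_n\in U$ and $n>N$. Moreover $G_n$ is the *unique* inverse branch $H_n$ of $g^n$ on $U$ with $H_n(u_n)=\kappa$.

Summing over those $n$ for which $H_n$ exists, and changing variables,
$$\hat\mu(Y\cap\{z_0\in U\})\le\sum_{n>N}\mu\big(H_n(U)\cap\{q_n\le\theta^n\}\big)\le\sum_{n>N}\theta^n\mu(U)<\beta\mu(U).$$
This is a contradiction. ∎

Theorem A is proved.

## 4. Transversality

**Proposition 6.** *If $\sum|D_n|^{-1/2}<\infty$, then $\sigma:=\sum_{n\ge0}1/D_n\ne0$.*

The use of a quadratic differential follows Levin [Lv] and, for exponential maps, [MS, UZ]. Theorem A lets us avoid any hypothesis on the postsingular set.

*Proof.* Work with $f(z)=\lambda e^z$, and put $v_j=f^j(0)=u_j-\kappa$ and $a_j=1/D_j$. Then $v_0=0$, $a_0=1$ and $a_{j+1}v_{j+1}=a_j$.

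Suppose $\sigma=0$. Then $\sum a_j=\sum a_jv_j=0$, and both series converge absolutely. So, almost everywhere,
$$Q(z):=\sum_j\frac{a_j}{z-v_j}=\sum_ja_j\gamma_j(z),$$
where
$$\gamma_j(z)=\frac1{z-v_j}-\frac1z-\frac{v_j}{z^2}=\frac{v_j^2}{z^2(z-v_j)} .$$

We have $\int_{|z|>1}|\gamma_j|\le C+C|v_j|\log(2+|v_j|)$. For $j\ge2$,
$$|a_jv_j|\log(2+|v_j|)\le|a_{j-1}|(C+|v_{j-1}|)=C|a_{j-1}|+|a_{j-2}| .$$
Hence $\sum_j\int_{|z|>1}|a_j\gamma_j|<\infty$. The first series for $Q$ converges absolutely in $L^1$ of the unit disc. So $Q\in L^1(\mathbb C)$, and $\sum_{j,k}a_j\gamma_j(z+2\pi ik)$ converges absolutely for almost every $z$.

Write $w=f(z)$. With symmetric summation in $k$,
$$\sum_k\frac1{z+2\pi ik-v_j}=\frac12\coth\frac{z-v_j}2=\frac12+\frac{v_{j+1}}{w-v_{j+1}} .$$
On summing against $a_j$, the terms independent of $j$ or proportional to $v_j$ cancel. Therefore, almost everywhere,
$$\sum_kQ(z+2\pi ik)=\sum_{j\ge1}\frac{a_jv_j^2}{w-v_j}=w^2Q(w).\tag{5}$$

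It follows that $|Q(w)|\le\sum_{f(z)=w}|Q(z)|/|f'(z)|^2$. Both sides have the same integral, so they are equal. Thus $|Q|$ is an integrable invariant density. By Theorem A, for almost every $z$ **at most one term on the left of (5) is non-zero**.

We now choose $x\in\mathbb R$, with $s=|\lambda|e^x$, such that:

1. (5) and the last assertion hold almost everywhere on the line $\operatorname{Re}z=x$;
2. $\sum_j|a_j|/|x-\operatorname{Re}v_j|<\infty$;
3. $\sum_{j\ge1}|a_j|\,s/\big|s-|v_j|\big|<1$.

Condition 1 holds for almost every $x$ by Fubini's theorem. So does condition 2, because the sum of the square roots of its terms is locally integrable in $x$.

For condition 3, consider the mean of $\big(s/\big|s-|v_j|\big|\big)^{1/2}$ over $s\in[\epsilon,2\epsilon]$. It is bounded by an absolute constant. For $j\ge1$ it tends to $0$ with $\epsilon$, because $v_j\ne0$. By dominated convergence, the sum of the square roots of the terms in condition 3 is less than $1$ on a set of $s$ of positive measure. So a suitable $x$ exists.

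On the line $\operatorname{Re}z=x$, the function $Q$ is continuous by condition 2. The function $\Psi(z)=w^2Q(w)$ is continuous and nowhere zero there, since $|wQ(w)-1|<1$ by condition 3. By condition 1 and continuity, $Q(z)\in\{0,\Psi(z)\}$ on the whole line.

The line is connected, so $Q\equiv0$ or $Q\equiv\Psi$ on it. In the first case (5) fails. In the second, every term on its left is non-zero. Both are contradictions. ∎

## 5. Proof of Theorem B

Quantities written without an argument are evaluated at $\kappa$. For $n\ge1$ put
$$x_n=\operatorname{Re}u_n,\qquad r_n=|D_n|/S_{n-1}.$$
Then
$$\log S_N=\sum_{n=1}^N\log(1+r_n),\qquad r_{n+1}=e^{x_n}\frac{r_n}{1+r_n}.\tag{6}$$

**Lemma 7.** *Let $\kappa$ be Collet–Eckmann and let $A\ge\sum1/|D_j|$. Choose $\eta>0$ with $(e^{2A\eta}-1)A\le|\sigma|/4$. Let $n\ge1$ satisfy $\sum_{j>n}1/|D_j|\le|\sigma|/4$. Then for $t\in\Delta_n:=B(\kappa,\eta/S_{n-1})$ and $j\le n$,*
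$$|u_j(t)-u_j|\le2A|t-\kappa||D_j|,\qquad|D_j(t)|\le2|D_j|,\qquad\Big|\frac{u_n'(t)}{\sigma D_n}-1\Big|\le\frac12 .$$

*Proof.* From $u_{j+1}'=e^{u_j}u_j'+1$ we get $u_j'(t)=\sum_{i\le j}D_j(t)/D_i(t)$. Suppose the first inequality holds on $\Delta_n$ for all indices less than $j$. Then for $i\le j$,
$$D_j(t)/D_i(t)=e^{\theta_{ij}}D_j/D_i\quad\text{with }|\theta_{ij}|\le2A\eta .$$
Taking $i=0$ gives the second inequality. Summing over $i$ gives
$$\Big|u_j'(t)/D_j-\sum_{i\le j}1/D_i\Big|\le|\sigma|/4 .$$
So $|u_j'(t)|\le2A|D_j|$, and integration completes the induction. The case $j=n$ gives the third inequality. ∎

Fix $0<b\le\eta|\sigma|/2$. Lemma 7 and (E) give the following transfer principle.

**(T)** Let $0<s\le br_n$ and $\Delta=B(\kappa,2s/|\sigma D_n|)\subset\Delta_n$. Then $t\mapsto u_n(t)$ is injective on $\Delta$ and covers $B(u_n,s)$. The preimage in $\Delta$ of a Borel set $X\subset B(u_n,s)$ has area at least $|\Delta|\,|X|/(9\pi s^2)$.

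### Step 1. Typical Collet–Eckmann parameters have no large jumps

Let $\kappa$ be a Collet–Eckmann parameter that is a Lebesgue density point of the set of such parameters. Put $\ell_n=\log S_n+10$. We claim that $br_n<4\ell_n$ for all large $n$.

Otherwise we can apply (T) with $s=4\ell_n$ for arbitrarily large $n$. The set
$$X=\{\zeta:\ |\operatorname{Re}\zeta|\ge\ell_n,\ \cos\operatorname{Im}\zeta\le-\tfrac12\}$$
fills a definite proportion of every disc of radius $4\ell_n$. Let $t\in\Delta$ with $u_n(t)\in X$, and write $x=\operatorname{Re}u_n(t)$. Recall that $S_n(t)\le2S_n$.

- If $x\le-\ell_n$, then $t$ is hyperbolic by Lemma 1(b).
- If $x\ge\ell_n$, then $\operatorname{Re}u_{n+1}(t)\le-e^x/2+|t|$ and $\log S_{n+1}(t)\le2x$. For large $n$, $t$ is again hyperbolic by Lemma 1(b).

So hyperbolic parameters fill a definite proportion of arbitrarily small discs centred at $\kappa$. This contradiction proves the claim.

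By (6), $\log S_n\le C+n\log(C\ell_n)$, so $\log S_n=O(n^{4/3})$. Also $x_n=\log|D_{n+1}/D_n|$, and $|D_n|$ is bounded below. Hence, for all large $n$,
$$\log S_n\le n^{3/2},\qquad1+r_n\le n^2,\qquad|x_n|\le n^2.\tag{7}$$

Now suppose that Theorem B is false. Almost every Collet–Eckmann parameter satisfies (7) for large $n$. Almost every one has no attracting or indifferent cycle, and hence has $J=\mathbb C$. So there is a bounded Borel set $\mathcal E$ of positive area on which the following hold with uniform constants:

- $J=\mathbb C$, $\ |\sigma|\ge1/C$, and $|D_n|\ge e^{\gamma n}/C$, where $\gamma>0$;
- Lemma 7, (T) and (7) hold for $n\ge n_0$, with fixed $A,\eta,b$.

Put $\delta=\gamma/4$. Let $L\ge50$ be a large constant, depending only on $\gamma,b,n_0$. Borrowing the terminology of [BC], call $n\ge n_0$ a *free time* for $\kappa\in\mathcal E$ if
$$\text{(F1)}\quad r_n\ge\delta\ \text{ and }\ |x_n|\le L,\qquad\text{or}\qquad\text{(F2)}\quad br_n\ge\max(100,-2x_n).$$
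Let $\Phi_N(\kappa)$ be the number of free times up to $N$.

### Step 2. There are many free times

A time $n\ge n_0$ that is not free is of one of three kinds:

- (a) $r_n<\delta$;
- (b) $r_n\ge\delta$, $\ x_n<-L$ and $br_n<2|x_n|$;
- (c) $r_n\ge\delta$, $\ x_n>L$ and $br_n<100$.

We bound the contribution of each kind to the sum in (6). By (7), any single time in $[n_0,N]$ contributes at most $2\log N$. Times of kind (a) contribute at most $\gamma N/4$ in total.

Let $n$ be of kind (b), and put $R=|x_n|$ and $p=\lfloor\sqrt R\rfloor$. For large $L$, (7) gives $S_p\le e^{R/2}$. Since $|u_{n+1}-\kappa|=e^{-R}$, Lemma 1(a) gives, for $0\le j\le p$,
$$r_{n+1+j}\le\frac{|D_{n+1+j}|}{|D_n|}\le\tfrac54e^{-R}|D_j|\le2e^{-R/2}<\delta .$$
So $n$ is immediately followed by at least $\sqrt R$ times of kind (a). Its own contribution is at most $\log(1+2R/b)$, which is at most $\frac\gamma8\sqrt R$ for large $L$. Treating the last such time separately, times of kind (b) contribute at most $\gamma N/8+2\log N$.

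Let $n$ be of kind (c). For large $L$, (6) gives
$$r_{n+1}\ge e^L\delta/(1+\delta)\ge\max(\delta,100/b).$$
So $r_{n+1}\ge r_n$, and $n+1$ is free or of kind (b). Unless $n=N$, we charge the contribution of $n$ to $n+1$.

Altogether,
$$\gamma N-C\le\log S_N\le C+\frac{\gamma N}4+2\Big(\frac{\gamma N}8+2\log N+2\Phi_N\log N\Big)+2\log N .$$
Hence, for all large $N$,
$$\Phi_N\ge\frac{\gamma N}{10\log N}\quad\text{on }\mathcal E.\tag{8}$$

### Step 3. On average there are few free times

Let $\kappa_0\in\mathcal E$ be a density point of $\mathcal E$. Take $\varepsilon$ from Lemma 2, for this $L$ and for $\delta_0=\min(1,b\delta)$. Put $U=B(\kappa_0,\varepsilon)$ and $\mathcal E'=\mathcal E\cap B(\kappa_0,\varepsilon/2)$, so $|\mathcal E'|>0$. Choose $n_1\ge n_0$ such that $\Delta_n\subset U$ whenever $\kappa\in\mathcal E'$ and $n\ge n_1$.

Let $N$ be large and $T=N^3$. Define
$$\tau(t)=\inf\{j:\operatorname{Re}u_j(t)>T\},\qquad W_n=\{t\in U:\ n<\tau(t)\le n+\log T\}.$$
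Each $t$ lies in at most $\log T$ of the sets $W_n$. Therefore
$$\sum_n|W_n|\le|U|\log T.\tag{9}$$

Suppose $n\in[n_1,N]$ is free for $\kappa\in\mathcal E'$. For $t\in\Delta_n$ and $j\le n$, Lemma 7 and (7) give
$$\operatorname{Re}u_j(t)\le\operatorname{Re}u_j+2A\eta\max(1,r_n)\le CN^2<T .$$
So $\tau>n$ on $\Delta_n$.

Put $s=\delta_0$ in case (F1), and $s=br_n$ otherwise. Then $B(u_n,s)$ contains at least $cs^2$ disjoint admissible discs. In case (F1) it is itself admissible. In case (F2) it contains $B(u_n+3s/4,s/4)$, which lies in the right half-plane and has radius at least $25$.

Take $\Delta$ from (T). On each admissible disc apply Lemma 2, with $k$ the inverse of $t\mapsto u_n(t)$ on $\Delta$. For this choice, $\varphi_j=u_{n+j}\circ k$. Thus $\tau\circ k\le n+\log T$ on a subset of $B(u_n,s)$ of area at least $cs^2/\log T$. By (T),
$$|W_n\cap\Delta|\ge c|\Delta|/\log T .$$

Every $\kappa\in\mathcal E'$ for which $n$ is free is the centre of such a disc $\Delta$. Vitali's covering lemma gives
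$$|\{\kappa\in\mathcal E':n\text{ is free}\}|\le C|W_n|\log T .$$
Summing over $n$ and using (9),
$$\int_{\mathcal E'}\Phi_N\le n_1|\mathcal E'|+C(\log N)^2 .$$
This contradicts (8) as $N\to\infty$. Theorem B is proved. ∎

## 6. Proof of Theorem C

Call an entire function $f$ *thick* if there are $c,C,M>0$ such that, for every large $R$, the annulus $\{R<|z|<CR\}$ contains a disc of radius $cR$ on which $|f|\le M$.

### The function

A tree with straight edges has *bounded geometry* if:

- angles between adjacent edges are bounded below;
- adjacent edges have comparable lengths;
- $\operatorname{diam}e/\operatorname{dist}(e,e')$ is bounded for non-adjacent edges $e,e'$.

**Folding theorem** (Bishop [Bi1, Theorem 1.1]; see also [Bi2, Theorem 3.1]). *Let $\mathcal T$ be an unbounded, locally finite plane tree of bounded geometry. Let $\tau$ map each complementary component conformally onto the right half-plane, with $\infty\mapsto\infty$. Suppose the image of each side of each edge has length at least $\pi$. Then there are an entire function $f$ and a quasiconformal homeomorphism $\phi$ of $\mathbb C$ such that*
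$$f\circ\phi=\cosh\circ\,\tau\quad\text{outside}\quad\mathcal T(r)=\bigcup_e\{z:\operatorname{dist}(z,e)\le r\operatorname{diam}e\}.$$
*Here $r$ depends only on the bounded geometry constants. The function $f$ has no finite asymptotic values, and its only critical values are $\pm1$. Its local degrees are at most four times the maximal valence of $\mathcal T$.*

Let $\mathcal T$ be the union of the imaginary axis and the rays $i2^k+[0,\infty)$, $k\ge0$. Fix a positive integer $m$. Divide the $k$-th ray and the segment $[i2^k,i2^{k+1}]$ into edges of length $2^k/m$. Divide the axis below $i$ into edges of length $1/m$. The bounded geometry constants, and hence $r$, can be taken independent of $m$. Choose $m>8r$.

Define
$$\tau(z)=\begin{cases}-\Lambda z,&\operatorname{Re}z<0,\\ \Lambda i(z-i)^2,&\operatorname{Re}z>0,\ \operatorname{Im}z<1,\\ \Lambda\sinh\!\big(\pi(2^{-k}z-\tfrac{3i}2)\big),&\operatorname{Re}z>0,\ 2^k<\operatorname{Im}z<2^{k+1}.\end{cases}$$
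For large $\Lambda$ the length condition holds, and we obtain $f$ and $\phi$.

Let $b_k=2^k(1+\frac{3i}2)$ and $B_k=B(b_k,2^k/4)$. These discs avoid $\mathcal T(r)$, and $\cosh\circ\,\tau$ maps them all onto the same bounded set. So $f$ is transcendental and is uniformly bounded on the sets $\phi(B_k)$.

Put $R_k=|\phi(b_k)-\phi(0)|$, so that $R_k\to\infty$. Since $\phi$ is quasisymmetric, $R_{k+1}\le CR_k$ and $\phi(B_k)\supset B(\phi(b_k),cR_k)$. Hence $f$ is thick.

The polynomial $q(s)=s^2(3-2s)$ has critical points $0$ and $1$, and fixes both. So $h=q(f^2)$ has all its critical values in $\{0,1\}$. The infinitely many solutions of $f^2=\frac32$ are simple zeros of $h$. Choose two of them, $y_0\neq y_1$, and set
$$F(z)=h\big(y_0+(y_1-y_0)z\big).$$

Then $F$ is thick and has no finite asymptotic values. Its critical values lie in $\{0,1\}$ and its local degrees are bounded by some $d$. Also $F(0)=F(1)=0$, and neither $0$ nor $1$ is critical. So an orbit passes through a critical point at most once. Consequently *every* iterate $F^n$ has no finite asymptotic values, is a covering over $\Omega=\mathbb C\setminus\{0,1\}$, and has local degrees at most $d$.

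### The measure

For $n\ge1$, let $\mu_n$ be the image under $F^n$ of normalised spherical area. On $\Omega$ its density is
$$\rho_n=\frac1\pi\sum_G\frac{|G'|^2}{(1+|G|^2)^2},$$
where $G$ runs over the local inverse branches of $F^n$. All constants below are independent of $n$.

*Regularity.* On any disc in $\Omega$, each $G$ is univalent and omits $0$. By Koebe's theorems, $|G''/G'|$ and $|G'/G|$ are at most $4/\operatorname{dist}(w,\{0,1\})$ at $w$. Hence
$$|\nabla\log\rho_n(w)|\le C/\operatorname{dist}(w,\{0,1\}).\tag{10}$$
Since $\int\rho_n=1$, the $\rho_n$ are locally uniformly bounded and equicontinuous on $\Omega$.

*Near $p\in\{0,1\}$.* Choose a periodic point $y\ne0$ of $F$. Choose $s\le\frac12$ so that $B(0,s)$ and $B(1,s)$ avoid its orbit. Each component of $F^{-n}(B(p,s))$ is the image of the unit disc under a univalent map $\psi$ with $F^n(\psi(\zeta))=p+s\zeta^\nu$ and $1\le\nu\le d$.

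The map $\psi$ omits $y$. By Koebe's theorems, its spherical derivative has uniformly bounded distortion on $\{|\zeta|\le2^{-1/d}\}$. Summing over the components,
$$\mu_n(B(p,s/4))\le C\mu_n\{s/4\le|w-p|\le s/2\}.\tag{11}$$

*Near infinity.* By (10), $\rho_n$ varies by a bounded factor on each large annulus $\{R<|w|<CR\}$. By thickness, a definite proportion of the $\mu_n$-mass of this annulus is mapped into $\{|w|\le M\}$. Summing over annuli gives $R_1\ge2$ such that
$$\mu_{n+1}\{|w|\le R_1\}\ge c\,\mu_n\{|w|>R_1\}.\tag{12}$$

*The limit.* Let $K=\{|w|\le R_1\}\setminus(B(0,s/4)\cup B(1,s/4))$, a compact subset of $\Omega$. By (11) and (12), $\mu_n(K)+\mu_{n+1}(K)\ge c$ for all $n$.

A subsequence of the averages $\bar\rho_N=\frac1N\sum_{n=1}^N\rho_n$ converges locally uniformly on $\Omega$ to a function $\rho$. We have $\int\rho\le1$ and $\int_K\rho>0$. By (10), $\rho>0$ throughout $\Omega$.

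Let $\mathcal L\rho(w)=\sum_{F(z)=w}\rho(z)/|F'(z)|^2$. Then $\mathcal L\bar\rho_N-\bar\rho_N=(\rho_{N+1}-\rho_1)/N\to0$ on $\Omega$. Fatou's lemma gives $\mathcal L\rho\le\rho$. Since $\mathcal L$ preserves integrals, $\mathcal L\rho=\rho$ almost everywhere. After normalisation, $\rho$ is the density of an invariant probability measure equivalent to area.

Finally, almost every point is recurrent, so every Fatou component would have to be a periodic Siegel disc. Then $F$ would be injective on its Fatou set. That set is open and completely invariant, and every point of $\Omega$ has infinitely many preimages. So the Fatou set is empty. ∎

## References

[A] M. Aspenberg, *The Collet–Eckmann condition for rational functions on the Riemann sphere*, Math. Z. 273 (2013).

[AC] M. Aspenberg, W. Cui, *Perturbations of exponential maps: non-recurrent dynamics*, arXiv:2206.11093.

[Ba] A. Badeńska, *Misiurewicz parameters in the exponential family*, Math. Z. 268 (2011).

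[BC] M. Benedicks, L. Carleson, *The dynamics of the Hénon map*, Ann. of Math. 133 (1991).

[BD] J.-Y. Briend, J. Duval, *Deux caractérisations de la mesure d'équilibre d'un endomorphisme de $\mathbb P^k(\mathbb C)$*, Publ. Math. IHÉS 93 (2001).

[Bi1] C. J. Bishop, *Constructing entire functions by quasiconformal folding*, Acta Math. 214 (2015).

[Bi2] C. J. Bishop, *Models for the Speiser class*, Proc. London Math. Soc. 114 (2017).

[D1] N. Dobbs, *Nice sets and invariant densities in complex dynamics*, arXiv:0902.3140.

[D2] N. Dobbs, *Perturbing Misiurewicz parameters in the exponential family*, Comm. Math. Phys. 335 (2015); arXiv:1206.6688.

[DS] N. Dobbs, B. Skorulski, *Non-existence of absolutely continuous invariant probabilities for exponential maps*, arXiv:0801.0075.

[E] A. Eremenko, *On the iteration of entire functions*, Banach Center Publ. 23 (1989).

[EL] A. Eremenko, M. Lyubich, *Dynamical properties of some classes of entire functions*, Ann. Inst. Fourier 42 (1992).

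[H] J.-M. Hemke, *Recurrence of entire transcendental functions with simple post-singular sets*, Fund. Math. 187 (2005).

[J] M. Jakobson, *Absolutely continuous invariant measures for one-parameter families of one-dimensional maps*, Comm. Math. Phys. 81 (1981).

[KS] J. Kotus, G. Świątek, *No finite invariant density for Misiurewicz exponential maps*, C. R. Math. Acad. Sci. Paris 346 (2008).

[Le] F. Ledrappier, *Some properties of absolutely continuous invariant measures on an interval*, Ergodic Theory Dynam. Systems 1 (1981).

[Li] W. R. Lim, *Wandering continua, renormalization, and Lebesgue measure on Julia sets*, arXiv:2611.05949.

[Lv] G. Levin, *On an analytic approach to the Fatou conjecture*, Fund. Math. 171 (2002).

[Ly] M. Lyubich, *Measurable dynamics of the exponential*, Siberian Math. J. 28 (1987).

[Mc] C. McMullen, *Area and Hausdorff dimension of Julia sets of entire functions*, Trans. Amer. Math. Soc. 300 (1987).

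[MS] P. Makienko, G. Sienra, *Poincaré series and instability of exponential maps*, Bol. Soc. Mat. Mexicana 12 (2006).

[R1] M. Rees, *Positive measure sets of ergodic rational maps*, Ann. Sci. École Norm. Sup. 19 (1986).

[R2] M. Rees, *The exponential map is not recurrent*, Math. Z. 191 (1986).

[UZ] M. Urbański, A. Zdunik, *Instability of exponential Collet–Eckmann maps*, Israel J. Math. 161 (2007).

[WZ] X. Wang, G. Zhang, *Most of the maps near the exponential are hyperbolic*, Illinois J. Math. 52 (2008).
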